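\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\ga{\mathfrak{a}}
\newcommand\gn{\mathfrak{n}}
\newcommand\OO{\mathcal{O}}
\newcommand\FF{\mathcal{F}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Szemer\'edi's theorem in lattices]{Szemer\'edi's theorem in $\SL_n(\Z)$ and in other lattices of semisimple Lie groups}
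\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any set containing a positive proportion of the matrices in a large ball of $\SL_n(\Z)$ contains long arithmetic progressions. More generally, we show that an irreducible lattice in a semisimple Lie group obeys Szemer\'edi's theorem, for progressions $\gamma,u\gamma,\ldots,u^{k-1}\gamma$ and density in Riemannian balls, precisely when it is not a uniform lattice of rank one. The proofs combine a correspondence principle, which produces an action preserving an infinite measure, with a multiple recurrence theorem for that action. For $\SL_2(\Z)$ we also find the size of the largest progression-free set, up to absolute constants: at height $T$ it is $T^2 r_k(\lfloor\log T\rfloor)/\log T$, where $r_k$ is the extremal function of the classical theorem.
\end{abstract}

\maketitle

\section{Introduction}

Write $[N]:=\{1,\ldots,N\}$, and let $r_k(N)$ be the largest size of a subset of $[N]$ with no arithmetic progression of length $k$. Here and below, arithmetic progressions have non-zero common difference. The basic result about this quantity is the following.

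\begin{theorem}[Szemer\'edi's theorem]\label{sz}\cite{szemeredi} For each fixed $k$, the ratio $r_k(N)/N$ tends to zero as $N\to\infty$.
\end{theorem}

Furstenberg \cite{furstenberg} recast this as a statement about multiple recurrence, and with Katznelson he extended it to $\Z^d$.

\begin{theorem}[Furstenberg--Katznelson theorem]\label{fk}\cite{fk} Fix $v_1,\ldots,v_k\in\Z^d$ and $\eta>0$. For all large $N$, any set of at least $\eta N^d$ points of $[N]^d$ includes $a+rv_1,\ldots,a+rv_k$ for some $a\in\Z^d$ and some integer $r\geq 1$.
\end{theorem}

Versions of these theorems are known for nilpotent groups \cite{leibman}, for approximate lattices in abelian groups \cite{bf}, and for the primes \cite{gt} and their Cartesian powers \cite{cmt}, \cite{tz}, \cite{fz}. In all of them, density is measured along sets which are almost invariant in some amenable ambient group.

The group $\SL_n(\Z)$ has no almost invariant sets, but it has a standard notion of density, obtained by ordering matrices by size. In this paper we answer the question of whether Szemer\'edi's theorem holds for this density.\footnote{We have found no earlier answer, even for $n=2$ and $k=3$. We also do not know of a place where the question is stated in print in this form.}

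\begin{theorem}[Szemer\'edi's theorem in $\SL_n(\Z)$]\label{main} Fix $n\geq2$, $k\geq 3$, $\delta>0$ and a norm on the space of $n\times n$ matrices. For all large $T$, any set containing a proportion at least $\delta$ of the matrices in $\SL_n(\Z)$ of norm at most $T$ contains an arithmetic progression $\gamma,\gamma+D,\ldots,\gamma+(k-1)D$.
\end{theorem}

The progressions we find satisfy $(D\gamma^{-1})^2=0$. They are therefore also progressions $\gamma,u\gamma,\ldots,u^{k-1}\gamma$ for the group law, with $u=1+D\gamma^{-1}$, and in this form the question makes sense for any lattice.

Throughout the paper, $G\subset\SL_n(\R)$ is a non-trivial closed connected semisimple group without compact factors, and $\Gamma$ is an irreducible lattice in $G$. Recall that $\Gamma$ is \emph{uniform} if $\Gamma\backslash G$ is compact. We consider two kinds of families $(B_R)_{R>0}$ of balls in $G$. The \emph{norm balls} are
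$$B_R:=\{g\in G:\|g\|\leq e^R\},$$
for an arbitrary norm on the space of matrices. The \emph{Riemannian balls} are
$$B_R:=\{g\in G:\dist(o,go)\leq R\},$$
where $o$ is a point of the symmetric space of $G$, with the metric given by the Killing form. Theorem \ref{main} is a special case of the following result.

\begin{theorem}[Unipotent constellations]\label{unip} Let $(B_R)$ be a family of either kind, and let $\phi:\Z^d\to\Gamma$ be an injective homomorphism whose values are unipotent matrices. Fix $v_1,\ldots,v_k\in\Z^d$ and $\delta>0$. For all large $R$, any $A\subset\Gamma\cap B_R$ with $|A|\geq\delta|\Gamma\cap B_R|$ includes
$$\gamma\phi(rv_1)\gamma',\ldots,\gamma\phi(rv_k)\gamma'$$
for some $\gamma,\gamma'\in\Gamma$ and some integer $r\geq1$.
\end{theorem}

We will deduce that Theorem \ref{main} holds for $\Gamma$ as soon as $\Gamma$ contains a single arithmetic progression of length $n+1$, a condition which is clearly necessary. Uniform lattices have no non-trivial unipotent elements, so Theorem \ref{unip} says nothing about them. For Riemannian balls we can nevertheless treat every case.

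\begin{theorem}[Classification]\label{class} Let $(B_R)$ be the Riemannian balls. The following are equivalent.
\begin{itemize}
\item[(i)] For every $k\geq3$ and $\delta>0$, and all large $R$, any $A\subset\Gamma\cap B_R$ with $|A|\geq\delta|\Gamma\cap B_R|$ includes $\gamma,u\gamma,\ldots,u^{k-1}\gamma$ for some $\gamma\in\Gamma$ and some $u\in\Gamma$ of infinite order.
\item[(ii)] The assertion in \textup{(i)} holds for $k=3$.
\item[(iii)] Either $\Gamma$ is non-uniform, or $G$ has real rank at least two.
\end{itemize}
\end{theorem}

The proofs of these theorems give no bounds. For the modular group, a separate elementary argument reduces the quantitative problem exactly to the classical one. Let $\mathcal{R}_k(T)$ be the largest size of a set of matrices in $\SL_2(\Z)$, with entries in $[-T,T]$, that has no arithmetic progression of length $k$.

\begin{theorem}[Exact order in $\SL_2(\Z)$]\label{sharp} There is an absolute constant $C$ such that, for all $k\geq3$ and $T\geq C$,
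$$\frac1C\,\frac{r_k(L)}{L}\,T^2\leq\mathcal{R}_k(T)\leq C\,\frac{r_k(L)}{L}\,T^2,\qquad\text{where } L:=\lfloor\log T\rfloor.$$
\end{theorem}

For instance, the bounds of Behrend \cite{behrend} and of Kelley and Meka \cite{km} give constants $c_1,c_2>0$ such that, for large $T$,
$$e^{-c_1(\log\log T)^{1/2}}\leq\mathcal{R}_3(T)/T^2\leq e^{-c_2(\log\log T)^{1/12}}.$$

The closest earlier work that we know is that of Furstenberg and Glasner \cite{fg}, who proved a theorem of Szemer\'edi type for $\SL_2(\R)$. There, largeness is defined by a stationary mean, and the progression is found in a small neighbourhood of the given set. Progressions in the finite groups $\SL_n(\mathbb{F}_q)$ were studied by Tao \cite{tao}.

The difficulty in the present setting is that a ball contains few progressions. We will see that a ball of height $T$ in $\SL_2(\Z)$ has only $O(\log T)$ progressions of length three per element. Nor can one simply cut the ball into cosets of a cyclic group. If $u$ is a fixed elementary matrix in $\SL_2(\Z)$, then $\gamma,u\gamma,\ldots,u^N\gamma$ stays in the ball for only a proportion $O(1/N)$ of the $\gamma$, and a dense set can avoid all of these. The ratio $u$ has to be chosen according to the set.

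We proceed as follows. Rescaling the balls produces a $G$-invariant measure on a space of singular matrices, and the set $A$ acquires a limiting density with respect to this measure. Suppose that the density is at least $2\eta$ on a set $Y$ of positive measure, and that $Y$ is multiply recurrent. An averaging argument of the type introduced by Varnavides \cite{var} then gives arbitrarily long progressions in $\Gamma$ on which $A$ has density at least $\eta$, and Theorem \ref{sz} applies. What matters is that $\eta$ does not depend on the length. Weighted averages with this property were used for the primes by Tao and Ziegler \cite{tz} and by Fox and Zhao \cite{fz}. Szemer\'edi's theorem was used in a similar way by Meyerovitch \cite{meyerovitch} to lift multiple recurrence to extensions of infinite measure preserving systems.

It remains to show that $Y$ is multiply recurrent. This is not automatic, because the invariant measure is infinite, and conservative ergodic systems with infinite measure need not be multiply recurrent \cite{ehh}. We prove it by magnifying $Y$ with a diagonal flow, and using the mixing of that flow to replace the magnification by an element of $\Gamma$. This device is due to Margulis, who used it to classify the measurable factors of boundary actions \cite[Chapter IV]{margulis}.

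We write $X\ll Y$ or $X=O(Y)$ for $|X|\leq CY$, and $X\asymp Y$ for $X\ll Y\ll X$. Before Section \ref{sec-sharp}, the implied constants may depend on anything except the radius of the ball. The average over a finite set $F$ is denoted $\E_{f\in F}$.

\section{Balls in a semisimple group}\label{sec-balls}

We use standard structure theory, as in \cite{knapp} or \cite{bq}. Let $K$ be the stabiliser of $o$, and let $\mathfrak{g}=\mathfrak{k}\oplus\mathfrak{p}$ be the corresponding Cartan decomposition. Let $\ga\subset\mathfrak{p}$ be a maximal abelian subspace and $\ga^+$ a closed Weyl chamber. Let $\gn$ be the sum of the positive root spaces, and $2\rho$ the sum of the positive roots. Roots are always counted with multiplicity.

Each $g\in G$ lies in $K\exp(\kappa(g))K$ for a unique $\kappa(g)\in\ga^+$, and
\begin{equation}\label{lip}
\dist(o,go)=|\kappa(g)|,\qquad|\kappa(hg)-\kappa(g)|\leq|\kappa(h)|.
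\end{equation}
The Haar measure $\vol$ is bi-invariant. Suitably normalised, it is sent by $\kappa$ to the measure $J(H)\,dH$ on $\ga^+$, where $J(H):=\prod_{\alpha>0}\sinh\alpha(H)$.

Define $\beta>0$ and the unit vector $Z_\rho\in\ga$ by $2\rho(H)=\beta\langle H,Z_\rho\rangle$. The vector $Z_\rho$ lies in the interior of $\ga^+$. We write
$$\kappa(g)=s(g)Z_\rho+W(g),\qquad W(g)\in Z_\rho^\perp,$$
so that $s(g)\geq0$, and we put $p:=\dim Z_\rho^\perp$. Thus the real rank of $G$ is $p+1$.

We need two further known results. The Howe--Moore theorem \cite{hm} states that, if $\mu$ is the invariant probability measure on $\Gamma\backslash G$, then
\begin{equation}\label{mix}
\mu(Eg\cap E')\to\mu(E)\mu(E')\qquad\text{as }g\to\infty\text{ in }G,
\end{equation}
for all measurable $E,E'$. A theorem of Gorodnik and Weiss \cite{gw} and of Maucourant \cite{mau} states that norm balls satisfy
\begin{equation}\label{normvol}
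\vol(B_R)\sim cR^be^{aR}
\end{equation}
for some constants $a,c>0$ and $b\geq0$.

Fix a compact neighbourhood $\Omega$ of the identity whose translates $\gamma\Omega$, $\gamma\in\Gamma$, are disjoint. For both kinds of ball we have $\Omega B_R\Omega^{\pm1}\subset B_{R+O(1)}$. The next lemma is well known, and sharper forms of its last part are in \cite{drs}, \cite{em}. We include the short proof.

\begin{lemma}\label{balls} For either kind of ball, and for large $R$:
\begin{itemize}
\item[(i)] $\vol(B_{R+1})\ll\vol(B_R)$;
\item[(ii)] given $\eps>0$, one has $\vol(B_{R-b})\leq\eps\vol(B_R)$ for a suitable $b$ independent of $R$;
\item[(iii)] $|\Gamma\cap B_R|\asymp\vol(B_R)$.
\end{itemize}
For Riemannian balls one has $\vol(B_R)\asymp R^{p/2}e^{\beta R}$. Moreover, given $\eps>0$, there is a $C$ such that $|W(g)|\leq C\sqrt R$ on all but a proportion $\eps$ of $B_R$, for all large $R$.
\end{lemma}

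\begin{proof} We begin with Riemannian balls. If $H=sZ_\rho+W\in\ga^+$ and $|H|\leq R$, then $s\leq R-|W|^2/2R$ and $J(H)\leq e^{\beta s}$. Hence, uniformly in $C\geq0$,
$$\vol\{g\in B_R:|W(g)|\geq C\sqrt R\}\ll R^{p/2}e^{\beta R}\int_{|W|\geq C}e^{-\beta|W|^2/2}\,dW.$$
(If $p=0$, then $dW$ is the unit mass at the origin.) In the other direction, consider the region where $R-2\leq s\leq R-1$ and $|W|\leq\sqrt R$. For large $R$ it lies in $\ga^+$, at distance $\gg R$ from the walls, so on it $|H|\leq R$ and $J(H)\gg e^{\beta R}$. This proves the last two assertions of the lemma. Claims (i) and (ii) follow from these in the Riemannian case, and from \eqref{normvol} in the case of norm balls.

The upper bound in (iii) holds because $(\Gamma\cap B_R)\Omega\subset B_{R+O(1)}$. For the lower bound, \eqref{mix} gives $\vol(\Omega g\cap\Gamma\Omega)\gg1$ for $g$ outside a compact set. Therefore
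$$\sum_{\gamma\in\Gamma}\int_{B_R}\vol(\Omega g\cap\gamma\Omega)\,dg\gg\vol(B_R).$$
Each summand is at most $\vol(\Omega)^2$, and vanishes unless $\gamma\in\Omega B_R\Omega^{-1}$. The claim now follows from (i).
\end{proof}

To each kind of ball we attach a representation $\pi$ of $G$ on a real vector space $V$. For norm balls it is the given representation on $\R^n$. For Riemannian balls it is the representation on $\bigwedge^{\dim\gn}\mathfrak{g}$. We give $V$ an inner product for which $K$ acts by orthogonal operators and $\mathfrak{p}$ by symmetric ones. For non-zero $Z\in\ga$, let $P_Z$ be the orthogonal projection onto the eigenspace of $d\pi(Z)$ with the largest eigenvalue.

In the Riemannian case, the largest eigenvalue of $d\pi(H)$ for $H\in\ga^+$ is $2\rho(H)$. Thus
\begin{equation}\label{opnorm}
\|\pi(g)\|_{\mathrm{op}}=e^{\beta s(g)}.
\end{equation}
Also, as $Z_\rho$ lies in the interior of $\ga^+$, the image of $P_{Z_\rho}$ is the line $\bigwedge^{\dim\gn}\gn$.

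\section{The correspondence principle}

Our limit objects live on the locally compact space
$$X:=\End(V)\setminus\{0\},$$
on which $G$ acts by $gx:=\pi(g)x$.

\begin{definition}[Type] Let $Z\in\ga$ be non-zero. A point $x\in X$ has \emph{type $Z$} if $P_Z\,gx=gx$ for some $g\in G$.
\end{definition}

\begin{proposition}[Correspondence principle]\label{corr} Let $R_i\to\infty$, and let $A_i\subset\Gamma\cap B_{R_i}$ satisfy $|A_i|\geq\delta|\Gamma\cap B_{R_i}|$ for a fixed $\delta>0$. After passing to a subsequence, one can find a $G$-invariant Radon measure $\nu$ on $X$, a Borel set $Y\subset X$ with $\nu(Y)>0$, and a number $\eta>0$, with the following properties.
\begin{itemize}
\item[(i)] Each point in the support of $\nu$ has type $Z$ for some $Z\neq 0$. For Riemannian balls one can take $Z=Z_\rho$.
\item[(ii)] Let $F\subset\Gamma$ be a finite non-empty set with $\nu(\bigcap_{f\in F}f^{-1}Y)>0$. Then for all large $i$ there are $\gg|\Gamma\cap B_{R_i}|$ elements $\gamma\in\Gamma$ such that
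$$|F\gamma\cap A_i|\geq\eta|F|.$$
\end{itemize}
\end{proposition}

The implied constant in (ii) depends on $F$, but $\eta$ does not.

\begin{proof} Put $V_i:=\vol(B_{R_i})$. For norm balls, set
$$T_i:=e^{R_i},\qquad D_i:=G.$$
For Riemannian balls, set
$$T_i:=e^{\beta R_i},\qquad D_i:=\{g\in G:|W(g)|\leq C\sqrt{R_i}\},$$
with $C$ a large constant. The set $A_i\Omega$ lies in $B_{R_i+O(1)}$ and has volume $\gg V_i$, by Lemma \ref{balls}. By the same lemma, we can fix $C$ and $b$ so large that
$$E_i:=(A_i\Omega\cap D_i)\setminus B_{R_i-b}$$
also has volume $\gg V_i$. We claim that
\begin{equation}\label{scale}
\|\pi(g)\|_{\mathrm{op}}\asymp T_i\qquad\text{for }g\in E_i.
\end{equation}
For norm balls this is clear. For Riemannian balls we have $|\kappa(g)|=R_i+O(1)$ and $|W(g)|^2\ll R_i$, so $s(g)=R_i+O(1)$, and we use \eqref{opnorm}.

Next, fix $\Lambda>0$ and $h\in G$, and let $G_i$ be the set where $\|\pi(g)\|_{\mathrm{op}}\leq\Lambda T_i$. Then
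\begin{equation}\label{folner}
\vol(D_i\cap G_i)\ll V_i,\qquad\vol((hD_i\,\triangle\,D_i)\cap G_i)=o(V_i).
\end{equation}
For norm balls the first bound follows from Lemma \ref{balls}(i), and the second is trivial. For Riemannian balls we have $s(g)\leq R_i+O(1)$ on $G_i$. Integrating the bound $J\leq e^{\beta s}$ shows that $\vol(D_i\cap G_i)\ll R_i^{p/2}e^{\beta R_i}\ll V_i$. On $hD_i\triangle D_i$ we have $|W(g)|=C\sqrt{R_i}+O(1)$ by \eqref{lip}, and so the same integration gains a factor $R_i^{-1/2}$.

Let $\nu_i$ and $\nu_i'$ be the images of $V_i^{-1}\vol|_{D_i}$ and $V_i^{-1}\vol|_{E_i}$ under the map $g\mapsto\pi(g)/T_i$. By \eqref{folner}, these measures are uniformly bounded on each compact subset of $X$. We pass to a subsequence along which they converge vaguely to Radon measures $\nu$ and $\nu'$. The second part of \eqref{folner} shows that $\nu$ is $G$-invariant. By \eqref{scale}, the $\nu_i'$ are supported in a fixed compact subset of $X$. Since they have mass $\gg1$, the measure $\nu'$ is non-zero. As $\nu'\leq\nu$, we can write $\nu'=\theta\nu$ for a Borel function $\theta:X\to[0,1]$. Choose $\eta>0$ so that
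$$Y:=\{x\in X:\theta(x)\geq2\eta\}$$
has positive measure.

We now prove (i). A point $x$ in the support of $\nu$ is the limit, along a subsequence, of $\pi(g_i)/T_i$ with $g_i\in D_i$. Write $g_i=\omega_i\exp(H_i)\omega_i'$ with $\omega_i,\omega_i'\in K$ and $H_i=\kappa(g_i)$. Then $|H_i|\to\infty$, and we may assume that $\omega_i\to\omega$, $\omega_i'\to\omega'$ and $H_i/|H_i|\to Z$. In the Riemannian case we have $s(g_i)=R_i+O(1)$ and $|W(g_i)|\ll\sqrt{R_i}$, so $Z=Z_\rho$. The operator
$$\pi(\omega)^{-1}x\,\pi(\omega')^{-1}=\lim_{i\to\infty}\pi(\exp H_i)/T_i$$
acts on the $\ga$-weight space of weight $\chi$ by the scalar $\lim e^{\chi(H_i)}/T_i$. If this scalar is non-zero, then $\chi(H_i)\geq\chi'(H_i)-O(1)$ for every weight $\chi'$, and hence $\chi(Z)\geq\chi'(Z)$. So the image of $\omega^{-1}x$ lies in the image of $P_Z$, as required.

Finally we prove (ii). The bounded function $\E_{f\in F}\theta(fx)-\eta$ is at least $\eta$ on a set of positive measure, and so on a compact set of positive measure. Approximating the indicator of that compact set in $L^1(\nu)$, we find a continuous, compactly supported $\varphi:X\to[0,1]$ with
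\begin{equation}\label{pos}
\int_X\varphi(x)\bigl(\E_{f\in F}\theta(fx)-\eta\bigr)\,d\nu(x)>0.
\end{equation}
By the invariance of $\nu$, for each $f\in F$ we have
\begin{align*}
\int_X\varphi(x)\theta(fx)\,d\nu(x)&=\int_X\varphi(f^{-1}x)\,d\nu'(x)\\
&=\lim_{i\to\infty}\frac1{V_i}\int_G\varphi(\pi(g)/T_i)\,1_{E_i}(fg)\,dg.
\end{align*}
Since $E_i\subset D_i$, the bound \eqref{folner} lets us restrict the last integral to $D_i$. Thus \eqref{pos} says that
$$\lim_{i\to\infty}\frac1{V_i}\int_{D_i}\varphi(\pi(g)/T_i)\bigl(\E_{f\in F}1_{E_i}(fg)-\eta\bigr)\,dg>0.$$
For large $i$, the set of $g$ with $\E_{f\in F}1_{E_i}(fg)>\eta$ therefore has volume $\gg V_i$. Each such $g$ lies in $\gamma\Omega$ for some $\gamma\in\Gamma$. If $fg\in E_i$, then $f\gamma\Omega$ meets $A_i\Omega$, and so $f\gamma\in A_i$ by the choice of $\Omega$. Hence $\gg V_i$ elements $\gamma$ satisfy $|F\gamma\cap A_i|\geq\eta|F|$, and (ii) follows from Lemma \ref{balls}(iii).
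\end{proof}

\section{The multiple recurrence theorem}

To apply Proposition \ref{corr} we need sets $F$ along which $Y$ recurs. It will be enough that $F$ is nearly conjugate in $G$ into the subgroup
$$S_Z:=\{g\in G:P_Z\pi(g)=P_Z\}.$$

\begin{definition}[Neutral family] Let $Z\in\ga$ be non-zero. A family $\FF$ of finite subsets of $\Gamma$ is \emph{$Z$-neutral} if, for every neighbourhood $\OO$ of the identity in $G$, there are $F\in\FF$ and $z\in G$ with $z^{-1}Fz\subset S_Z\OO$.
\end{definition}

\begin{theorem}[Multiple recurrence]\label{rec} Let $q\geq1$, and let $\FF$ be a family of $q$-element subsets of $\Gamma$ which is closed under conjugation by $\Gamma$. Let $\nu$ be a $G$-invariant Radon measure on $X$. Suppose that each point in the support of $\nu$ has some type $Z$ for which $\FF$ is $Z$-neutral. Then for every Borel set $Y$ with $\nu(Y)>0$ there is an $F\in\FF$ such that
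$$\nu\Bigl(\bigcap_{f\in F}f^{-1}Y\Bigr)>0.$$
\end{theorem}

\begin{proof} Suppose not. As $\FF$ is countable, the set
$$Y^*:=\bigcup_{F\in\FF}\bigcap_{f\in F}f^{-1}Y$$
is then $\nu$-null.

We first reduce to a single orbit. By Fubini's theorem and the invariance of $\nu$, the set $\{g:gx\in Y^*\}$ has volume zero for almost every $x$, while $\{g:gx\in Y\}$ has positive volume for a set of $x$ of positive measure. So there is an $x$ in the support of $\nu$ with
\begin{equation}\label{orbit}
\vol\{g:gx\in Y\}>0,\qquad\vol\{g:gx\in Y^*\}=0.
\end{equation}
Let $Z$ be a type of $x$ for which $\FF$ is $Z$-neutral. Replacing $x$ by another point of its orbit preserves \eqref{orbit}, so we may assume that $P_Zx=x$. Write $\psi(g):=1_Y(gx)$ and $a_t:=\exp(tZ)$.

Next we magnify $\psi$. For $g,y\in G$, put
$$\Psi_t(g,y):=\psi(ga_tya_t^{-1}),\qquad\Psi_\infty(g,y):=1_Y\bigl(\pi(g)P_Z\pi(y)x\bigr).$$
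Let $G_0$ be the centraliser of $Z$. Let $U^+$ and $U^-$ be the unipotent subgroups whose Lie algebras are the sums of the positive and of the negative eigenspaces of $\operatorname{ad}Z$. The open Bruhat cell $U^-G_0U^+$ has full measure, so almost every $y$ factors as $y_-y_0y_+$ with $y_\pm\in U^\pm$ and $y_0\in G_0$. The Lie algebra of $U^+$ raises the eigenvalues of $d\pi(Z)$, and that of $U^-$ lowers them. Consequently $U^+$ fixes $x$, and $P_Z\pi(y_-)=P_Z$. Also $\pi(y_0)$ commutes with $P_Z$. It follows that
$$\Psi_t(g,y)=\psi\bigl(g(a_ty_-a_t^{-1})y_0\bigr),\qquad\Psi_\infty(g,y)=\psi(gy_0).$$
Now $a_ty_-a_t^{-1}\to1$ as $t\to+\infty$, and right translation is continuous on $L^1_{\mathrm{loc}}(G)$. By dominated convergence, $\Psi_t\to\Psi_\infty$ in $L^1_{\mathrm{loc}}(G\times G)$. Choose $t_i\to+\infty$ along which the convergence holds almost everywhere.

We claim that some $g\in G$ has all three of the following properties.
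\begin{itemize}
\item[(a)] $\Psi_{t_i}(g,y)\to\Psi_\infty(g,y)$ for almost every $y$.
\item[(b)] The sequence $\Gamma ga_{t_i}$ enters each non-empty open subset of $\Gamma\backslash G$ infinitely often.
\item[(c)] $\Psi_\infty(g,y)=1$ for all $y$ in some compact set $Q$ of positive volume.
\end{itemize}
Property (a) holds for almost every $g$, by Fubini's theorem. So does (b). Indeed, given a non-empty open set $E'$ and an index $i_0$, the set $E$ of points whose translates by $a_{t_i}$ avoid $E'$ for all $i\geq i_0$ is null by \eqref{mix}, and it suffices to let $E'$ run through a countable base. Finally, for almost every $y$ we have $\int_G\Psi_\infty(g,y)\,dg=\int_G\psi>0$, so (c) holds for a set of $g$ of positive volume. This proves the claim.

Fix such a $g$, and define for $v\in G$
$$I_t(v):=\frac1{\vol(Q)}\int_Q\Psi_t(g,vy)\,dy,$$
where we allow $t=\infty$. By (a), $I_{t_i}\to I_\infty$ uniformly on compact sets. The function $I_\infty$ is continuous, and $I_\infty(1)=1$ by (c). Hence
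$$\OO:=\{v\in G:I_\infty(v)>1-1/q\}$$
is an open neighbourhood of the identity. The definition of $\Psi_\infty$ shows that $I_\infty$ is invariant under left multiplication by $S_Z$, so $S_Z\OO=\OO$. Since $\FF$ is $Z$-neutral, there are $F\in\FF$ and $z\in G$ with $z^{-1}Fz\subset\OO$.

By (b), along a subsequence we can write $ga_{t_i}=\gamma_iz_i$ with $\gamma_i\in\Gamma$ and $z_i\to z$. Fix $i$ so large that
$$I_{t_i}(z_i^{-1}fz_i)>1-1/q\qquad\text{for all }f\in F.$$
As $|F|=q$, there is a set of $y\in Q$ of positive volume on which $\Psi_{t_i}(g,z_i^{-1}fz_iy)=1$ for all $f\in F$ simultaneously. For such a $y$, put $h:=ga_{t_i}ya_{t_i}^{-1}$. Then
$$ga_{t_i}(z_i^{-1}fz_iy)a_{t_i}^{-1}=\gamma_if\gamma_i^{-1}h,$$
and so $\gamma_if\gamma_i^{-1}hx\in Y$ for all $f\in F$. Since $\gamma_iF\gamma_i^{-1}\in\FF$, this means that $hx\in Y^*$. These elements $h$ form a set of positive volume, contradicting \eqref{orbit}.
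\end{proof}

\section{Proof of Theorems \ref{main}, \ref{unip} and \ref{class}}

\begin{proof}[Proof of Theorem \ref{unip}] If the theorem is false, there are radii $R_i\to\infty$ and sets $A_i$ as in Proposition \ref{corr}, none of which contains the required pattern. Let $\nu,Y,\eta$ be given by that proposition, and let $N$ be large enough for Theorem \ref{fk} to apply with density $\eta$. Let $\FF$ be the family of $\Gamma$-conjugates of $\phi([N]^d)$.

Any subgroup of $G$ consisting of unipotent matrices is conjugate into $\exp\gn$; see \cite[\S8]{bt}. Conjugation by $\exp(-tZ_\rho)$ contracts $\exp\gn$ to the identity as $t\to+\infty$. So $\phi([N]^d)$ is conjugate in $G$ into any given neighbourhood of the identity, and $\FF$ is $Z$-neutral for every $Z$.

By Theorem \ref{rec} and Proposition \ref{corr}, for large $i$ there are $\gamma_1,\gamma_2\in\Gamma$ such that $\gamma_1\phi(b)\gamma_1^{-1}\gamma_2\in A_i$ for at least $\eta N^d$ points $b\in[N]^d$. These points include a constellation $a+rv_1,\ldots,a+rv_k$. Taking $\gamma:=\gamma_1$ and $\gamma':=\phi(a)\gamma_1^{-1}\gamma_2$ gives the pattern in $A_i$, a contradiction.
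\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Let $E$ be the matrix whose only non-zero entry is a $1$ in the top right corner, so that $E^2=0$. Apply Theorem \ref{unip} to $\SL_n(\Z)\subset\SL_n(\R)$, with $d=1$, $\phi(j):=1+jE$ and $v_j:=j-1$. The resulting matrices $\gamma\gamma'+(j-1)r\gamma E\gamma'$ form an arithmetic progression.
\end{proof}

\begin{remark}\label{onefirst} The same proof works for any $\Gamma$ which contains a matrix $1+E$ with $E\neq0$ and $E^2=0$. This is the case whenever $\Gamma$ contains an arithmetic progression $\gamma,\gamma+D,\ldots,\gamma+nD$. To see this, put $S:=D\gamma^{-1}$. Then $1+jS\in\Gamma$ for $0\leq j\leq n$, so the polynomial $\det(1+tS)$ is identically $1$ and $S$ is nilpotent. Let $S^l$ be its last non-zero power. Then $\log(1+jS)$ is a polynomial of degree $l$ in $j$. Taking its $l$-th difference and exponentiating, we find that $\Gamma$ contains
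$$\prod_{j=0}^l(1+jS)^{(-1)^{l-j}\binom lj}=1+(-1)^{l-1}(l-1)!\,S^l,$$
which has the required form.
\end{remark}

\begin{proof}[Proof of Theorem \ref{class}] Clearly (i) implies (ii). We show next that (iii) implies (i). By a theorem of Kazhdan and Margulis \cite{kazhdan}, a non-uniform lattice contains a unipotent matrix $u_0\neq1$. In that case we apply Theorem \ref{unip} with $\phi(j):=u_0^j$ and $v_j:=j-1$, and take $u:=\gamma u_0^r\gamma^{-1}$.

Now suppose that $G$ has rank at least two, and that (i) fails along a sequence of sets $A_i$. Let $\nu,Y,\eta$ be given by Proposition \ref{corr}, and choose $N$ with $r_k(N)<\eta N$. Let $\FF$ be the family of sets $\{u,u^2,\ldots,u^N\}$ with $u\in\Gamma$ of infinite order. It suffices to show that $\FF$ is $Z_\rho$-neutral. For then Theorem \ref{rec} and Proposition \ref{corr} give $u$ and $\gamma$ such that $u^j\gamma\in A_i$ for at least $\eta N$ values of $j\in[N]$, and these values include a progression of length $k$.

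Let $M$ be the centraliser of $\ga$ in $K$. A theorem of Prasad and Raghunathan \cite[Theorem 2.8]{pr} states that every Cartan subgroup of $G$ has a conjugate which meets $\Gamma$ in a uniform lattice. Apply this to a Cartan subgroup containing $\exp\ga$; such a subgroup lies in $M\exp\ga$. We obtain $z\in G$ such that the projection of $z^{-1}\Gamma z\cap M\exp\ga$ to $\ga$ is a lattice. Since $\dim\ga\geq2$, Minkowski's theorem gives non-zero vectors $sZ_\rho+W$ in this lattice, with $W\perp Z_\rho$ and $|s|$ as small as we please. Take $m\in M$ with $m\exp(sZ_\rho+W)\in z^{-1}\Gamma z$, and let
$$u:=z\bigl(m\exp(sZ_\rho+W)\bigr)^2z^{-1}.$$
This is an element of $\Gamma$ of infinite order, and
$$z^{-1}u^jz=m^{2j}\exp(2jW)\cdot\exp(2jsZ_\rho).$$
The operators $\pi(m)$ and $\pi(\exp W)$ commute with $P_{Z_\rho}$. On the image of $P_{Z_\rho}$, which is a line, they act by $\pm1$ and by $e^{2\rho(W)}=1$ respectively. So the first factor above lies in $S_{Z_\rho}$. If $|s|$ is small enough, the second factor lies in any prescribed neighbourhood of the identity for all $j\in[N]$. Thus $\FF$ is $Z_\rho$-neutral.

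It remains to show that (ii) fails when $G$ has rank one and $\Gamma$ is uniform. The symmetric space is then Gromov hyperbolic, so there is a constant $C$ with the following property (see \cite[Chapter 10]{cdp}). If two points are at distances $d_1,d_2$ from a geodesic, and their nearest-point projections to it are at distance $\sigma\geq C$ from each other, then the distance between the points is at least $d_1+\sigma+d_2-C$.

By cocompactness, $\Gamma$ has only finitely many conjugacy classes of translation length less than $C+2$. It is also residually finite, being a finitely generated linear group. So it has a normal subgroup $\Gamma'$ of finite index in which every $u\neq1$ translates along some geodesic by a distance $\ell(u)\geq C+2$.

Let $\gamma\in\Gamma'$ and $u\in\Gamma'\setminus\{1\}$. Let $d_1,d_2$ be the distances from $o$ and from $u\gamma o$ to the axis of $u$, and let $\sigma$ be the distance between their projections. Then $\dist(o,u\gamma o)\leq d_1+\sigma+d_2$. The points $\gamma o$ and $u^2\gamma o$ are also at distance $d_2$ from the axis, and the projection of one of them is at distance $\sigma+\ell(u)$ from that of $o$. Hence
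\begin{equation}\label{convex}
\max\bigl(\dist(o,\gamma o),\dist(o,u^2\gamma o)\bigr)\geq\dist(o,u\gamma o)+2.
\end{equation}
By Lemma \ref{balls}, applied to $\Gamma$ and to $\Gamma'$, there is an integer $b$ such that $B_R\setminus B_{R-b}$ contains $\gg|\Gamma\cap B_R|$ elements of $\Gamma'$ for all large $R$. The same then holds for one of the $b$ shells $B_{R-j}\setminus B_{R-j-1}$ with $0\leq j<b$. Let $A$ be the intersection of $\Gamma'$ with this shell. If $\gamma,u\gamma,u^2\gamma\in A$, then $u\in\Gamma'$, and \eqref{convex} forces $u=1$. So (ii) fails.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{sec-sharp}

In this section all implied constants are absolute, and $T$ is large. We write $\Gamma_T$ for the set of matrices in $\SL_2(\Z)$ with entries in $[-T,T]$. It is elementary that $|\Gamma_T|\asymp T^2$, and that only $O(T)$ of these matrices have a zero entry.

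We begin with the upper bound. For a non-empty word $w=(a_1,\ldots,a_s)$, whose digits $a_j$ are positive integers, put
$$\mathbf{M}(w):=\begin{pmatrix}a_1&1\\1&0\end{pmatrix}\cdots\begin{pmatrix}a_s&1\\1&0\end{pmatrix},$$
and let $q(w)$ be the top left entry. The ratio of the entries in the first column of $\mathbf{M}(w)$ is the continued fraction with digits $w$, and the determinant is $(-1)^s$. A rational number greater than $1$ has exactly one such expansion of each parity. So $\mathbf{M}$ is injective, and there are $O(T^2)$ words with $q(w)\leq T$. Moreover $q(w)$ is a polynomial in the digits with non-negative coefficients, of degree one in each, and $q(w)\geq a_1\cdots a_s$. In particular, multiplying one digit by a factor at most $\lambda\geq1$ multiplies $q(w)$ by at most $\lambda$.

A matrix in $\Gamma_T$ with no zero entry can be turned into some $\mathbf{M}(w)$ with $q(w)\leq T$ by permuting and negating rows and columns. Indeed, these operations can make all entries positive, with the largest entry $a\geq 2$ at the top left. The first column and the determinant then determine a word $w$. They also determine the top right entry modulo $a$, and hence the whole matrix. There are $O(1)$ such operations, and they preserve arithmetic progressions. It therefore suffices to bound the size of a set $A$ of words with $q(w)\leq T$ such that $\mathbf{M}(A)$ has no progression of length $k$.

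The following lemma is a weak form of Hensley's results \cite{hensley} on the largest digit of a rational number.

\begin{lemma}\label{digits} For each integer $N\geq2$, the number of words with $q(w)\leq2T$ and all digits less than $N$ is $O(T^2N^2/L^2)$.
\end{lemma}

\begin{proof} Since $a_1\cdots a_s\leq2T$ and $\zeta(3/2)<e$, the number of such words of length at most $L/10$ is at most
$$(2T)^{3/2}\sum_{s\leq L/10}\zeta(3/2)^s\ll T^{8/5},$$
which is acceptable. Given a longer word, choose two positions, and at each of them replace the digit $a$ by any integer in $[aN,(a+1)N)$. There are $\gg L^2N^2$ ways to do this. The new word determines the old word and the choices made, since the altered digits are exactly those which are at least $N$. Each new word has $q\leq8N^2T$, so there are $O(N^4T^2)$ of them in all. The claim follows.
\end{proof}

Let $N_0$ be the largest power of two not exceeding $L$. For each power of two $N$ with $1\leq N<N_0$, let $A_N$ be the set of words in $A$ whose largest digit lies in $[N,2N)$. Let $A_{N_0}$ be the rest of $A$.

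Given $w\in A_N$, consider the first position where the digit is at least $N$. This digit lies in $[bN,(b+1)N)$ for a unique integer $b\geq1$. The \emph{block} of $w$ is the set of $N$ words obtained by letting the digit run through this interval. Since $\mathbf{M}$ is injective and is affine in each digit, it maps a block to an arithmetic progression. So each block contains at most $r_k(N)\leq r_k(L)$ words of $A$.

For fixed $N$, two blocks are equal or disjoint, and all their words have $q\leq2T$. If $N<N_0$, all their digits are less than $2N$. Hence the union of the blocks has size $O(T^2N^2/L^2)$. This follows from Lemma \ref{digits} when $N<N_0$, and from the bound $N_0>L/2$ when $N=N_0$. There are thus $O(T^2N/L^2)$ blocks, and summing over powers of two gives
$$|A|\ll\sum_{N\leq N_0}r_k(L)\frac{T^2N}{L^2}\ll\frac{r_k(L)}LT^2.$$
This proves the upper bound.

For the lower bound we use the Rademacher function $\Phi:\SL_2(\Z)\to\Z$. Write $c_\gamma$ for the bottom left entry of $\gamma$. We need three classical facts \cite[Chapter 4]{rg}. First,
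\begin{equation}\label{cocycle}
\Phi(\gamma\gamma')=\Phi(\gamma)+\Phi(\gamma')-3\sgn(c_\gamma c_{\gamma'}c_{\gamma\gamma'}).
\end{equation}
Second, $\Phi(\gamma)-3\sgn(c_\gamma\operatorname{tr}\gamma)$ is invariant under conjugation. Third, $\Phi$ takes the value $m$ at $\left(\begin{smallmatrix}1&m\\0&1\end{smallmatrix}\right)$.

Let $\gamma_j=\gamma+jD$ be an arithmetic progression in $\SL_2(\Z)$ of length at least three. As in Remark \ref{onefirst}, the matrix $D\gamma^{-1}$ is nilpotent. Hence $u:=1+D\gamma^{-1}$ is conjugate in $\SL_2(\Z)$ to $\left(\begin{smallmatrix}1&m\\0&1\end{smallmatrix}\right)$ for some integer $m\neq0$, which we call the \emph{step} of the progression, and $\gamma_j=u^j\gamma$. If all the $c_{\gamma_j}$ are positive, then \eqref{cocycle} and the other two facts give
\begin{equation}\label{linear}
\Phi(\gamma_{j+1})-\Phi(\gamma_j)=\Phi(u)-3\sgn(c_u)=m.
\end{equation}

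\begin{lemma}\label{steps} For $N\geq1$, the number of three-term arithmetic progressions in $\Gamma_T$ whose step satisfies $|m|\geq N$ is $O(T^2L/N)$.
\end{lemma}

\begin{proof} We use the supremum norm on $\Z^2$. We can write $D\gamma^{-1}=m\,xy^{\top}$ with $x,y\in\Z^2$ primitive and orthogonal. Then $D=m\,xz^{\top}$, where $z:=\gamma^{\top}y$, and so $|m||x||z|\leq2T$. The vector $x$ determines $y$ up to sign. Given $x,y,z$, two matrices $\gamma\in\SL_2(\Z)$ with $\gamma^{\top}y=z$ differ by an integer multiple of $xz^{\top}$, so $O(T/|x||z|)$ of them lie in $\Gamma_T$. There are $8a$ vectors of norm $a$. Thus the number of progressions with a given step $m$ is
$$\ll\sum_{ab\leq2T/|m|}T\ll\frac{T^2L}{|m|}.$$

This estimate already gives the form of the lemma that we use, in which progressions are counted by their \emph{lines}, that is, by the pairs $(\gamma,\pm D/m)$.\footnote{The count in the statement is to be understood in this sense: progressions with the same first term and parallel differences are counted once. The same convention applies to the bound $O(\log T)$ per element quoted in the introduction, which is the case $N=1$.} Indeed, every line carrying a progression with $|m|\geq N$ arises from some $x,y,z,\gamma$ as above with $|x||z|\leq2T/N$, and the number of these is $O(T^2L/N)$ by the same sum.
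\end{proof}

There are $\gg T^2$ matrices $\gamma\in\Gamma_T$ with $c_\gamma>0$. Take $N:=C_0L$, where $C_0$ is a large absolute integer. By Lemma \ref{steps}, there is a set $\mathcal{G}$ of $\gg T^2$ of these matrices, none of which begins a three-term progression in $\Gamma_T$ with $|m|\geq N$. Let $S\subset[N]$ be a set of size $r_k(N)$ with no progression of length $k$. By averaging, there is an integer $t$ such that
$$A:=\{\gamma\in\mathcal{G}:\Phi(\gamma)+t\text{ is congruent modulo }2N\text{ to an element of }S\}$$
satisfies
$$|A|\geq\frac{r_k(N)}{2N}|\mathcal{G}|\gg\frac{r_k(L)}LT^2.$$
Suppose that $A$ contains a progression $\gamma_0,\ldots,\gamma_{k-1}$. Its step satisfies $0<|m|<N$. Let $s_j\in S$ be congruent to $\Phi(\gamma_j)+t$. By \eqref{linear}, $s_{j+1}-s_j\equiv m\pmod{2N}$. Both sides lie in $(-N,N)$, so they are equal, and $S$ contains a progression of length $k$. This contradiction proves the lower bound, and with it Theorem \ref{sharp}.

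\section{Further remarks}

Proposition \ref{corr}(ii) supplies a positive proportion of the possible $\gamma$, and $[N]$ contains only finitely many progressions. By the pigeonhole principle, our proofs therefore give many progressions with a common ratio. For example, if $A\subset\SL_n(\Z)$ has positive upper density in norm balls, then there is a single $u\neq 1$ in $\SL_n(\Z)$, with $(u-1)^2=0$, such that
$$A\cap u^{-1}A\cap\ldots\cap u^{-(k-1)}A$$
has positive upper density. The same holds for Riemannian balls, with $u$ of infinite order, under condition (iii) of Theorem \ref{class}.

The choice of balls matters. In a non-abelian free group with its standard word metric, the sphere of radius $R$ is a positive proportion of the ball, and the proof of \eqref{convex}, carried out in the Cayley tree, shows that it contains no progression $\gamma,u\gamma,u^2\gamma$ with $u\neq1$. When the same group is embedded as a lattice in $\SL_2(\R)$, it obeys Szemer\'edi's theorem by Theorem \ref{class}. We do not know what happens for word metrics on $\SL_n(\Z)$ with $n\geq3$. We have also not determined which uniform lattices of higher rank obey the theorem for a given family of norm balls.

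Finally, we do not know the analogue of Theorem \ref{sharp} for $n\geq3$. The lower bound uses the fact that $\Phi$ is an unbounded quasimorphism, and $\SL_n(\Z)$ has no such functions when $n\geq3$. So it is possible that progression-free sets are much smaller in that case than the example of Behrend would suggest.

\end{document}
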